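\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newenvironment{restated}[2]
{\begin{trivlist}\item[\hskip\labelsep{\bfseries #1~\ref{#2}.}]\itshape}
{\end{trivlist}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\cs}{\mathbin{\#}}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Unknotting number, ribbon concordance, and\\ free products of cyclic groups}
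\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every band sum of two knots with determinants greater than one has unknotting number greater than one. The same holds for every knot to which their connected sum is ribbon concordant. This proves a conjecture of Imori, Park, and Taniguchi for all such summands, with no assumption of sliceness. The proof extends Howie's solution of the Scott--Wiegold conjecture to systems of equations. It also gives obstructions to untwisting number one and to surgery on a knot.
\end{abstract}

\section{Introduction}

Let $u(K)$ be the least number of crossing changes that turn a knot $K\subset S^3$ into the unknot. Little is known about how this \emph{unknotting number} behaves when knots are combined. The basic general result is due to Scharlemann~\cite{Sch}: a connected sum of two nontrivial knots never has unknotting number one.

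A \emph{band sum} of $K_1$ and $K_2$ is obtained by joining the components of the split link $K_1\sqcup K_2$ with a band, which may be knotted and may link both components arbitrarily. Imori, Park, and Taniguchi proposed that Scharlemann's theorem holds for every choice of band.

\begin{conj}[{\cite[Conjecture~1.1]{IPT}}]\label{conj:band}
If $K$ is a band sum of two nontrivial knots, then $u(K)>1$.
\end{conj}

We write $J\leq K$ if there is a \emph{ribbon concordance} from $J$ to $K$, that is, a smooth concordance without local maxima~\cite{Gor}. Miyazaki~\cite{Miy} proved that $K_1\cs\cdots\cs K_n\leq K$ for every band sum $K$ of $K_1,\dots,K_n$. Conjecture~\ref{conj:band} is therefore a test case for the open question of whether $J\leq K$ implies $u(J)\leq u(K)$.

The main theorem of \cite{IPT} concerns \emph{slice} knots $K\geq K_1\cs K_2$ for which one summand has nontrivial local equivalence class in filtered singular instanton theory. It shows that such a knot cannot be unknotted by crossing changes of a single sign, and hence that $u(K)>1$. In this article we drop the assumption that $K$ is slice, and we replace the instanton hypothesis by a condition on the determinants $\det K_j=|\Delta_{K_j}(-1)|$.

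Our result covers more moves than crossing changes. A \emph{rational tangle replacement} exchanges a trivial two-string tangle in a ball for another one with the same endpoints. Its \emph{distance} is $|ad-bc|$, where $a/b$ and $c/d$ are the slopes of the two tangles. A band move has distance $1$, a crossing change has distance $2$, and adding $n$ full twists to two strands has distance $2|n|$.

\begin{thm}\label{thm:main}
Suppose that $K_1\cs K_2\leq K$, where $\det K_1>1$ and $\det K_2>1$. Then no rational tangle replacement of distance at least two turns $K$ into the unknot. In particular, $u(K)>1$, and Conjecture~\ref{conj:band} holds for every band sum of $K_1$ and $K_2$.
\end{thm}

The hypothesis is easy to check and holds for many familiar knots.

\begin{cor}\label{cor:classes}
Conjecture~\ref{conj:band} holds whenever each summand is a nontrivial knot with at least one of the following properties: it is alternating; it is prime and has at most nine crossings; its Arf invariant is nonzero; its signature is not divisible by $8$.
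\end{cor}

We make three comments on Theorem~\ref{thm:main}. First, its hypothesis is not a condition on concordance classes. It applies when $K$ is not slice, and it also applies when both summands are slice; the theorem of \cite{IPT} applies in neither case.

Second, consider the sum of torus knots $J=T_{2,5}\cs -T_{2,3}$, where the minus sign denotes the reversed mirror image. Borodzik and Politarczyk~\cite{BP} showed that $J$ has algebraic unknotting number one. Moreover, $J$ bounds an immersed disk in $B^4$ with one double point whose complement has fundamental group $\Z$; see Remark~\ref{rmk:examples}. So neither the Seifert form of $J$ nor an obstruction to such disks can show that $u(K)>1$ for all $K\geq J$, as Theorem~\ref{thm:main} does. The same remark shows that the bound on the distance is sharp.

Third, we do not prove Conjecture~\ref{conj:band} in full. Our method says nothing when one of the two summands has determinant one. In particular, Theorem~\ref{thm:main} does not contain the theorem of \cite{IPT}, which covers some summands with trivial Alexander polynomial and also constrains the signs in longer unknotting sequences. Together, the two results show that a counterexample to the conjecture has a summand of determinant one, and that in a slice counterexample the instanton classes of both summands are trivial.

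With more summands, we can exclude more moves. A \emph{null-homologous twist} on $K$ is a $\pm1$--surgery on an unknotted curve having linking number zero with $K$. The \emph{untwisting number} $tu(K)\leq u(K)$ is the least number of such twists that turn $K$ into the unknot; see \cite{Ince}. We write $\pi(K)$ for the knot group.

\begin{thm}\label{thm:more}
Suppose that $K_1\cs\cdots\cs K_n\leq K$, where $\det K_j>1$ for every $j$.
\begin{itemize}
\item[(i)] If $n\geq3$, then no rational tangle replacement, and in particular no band move, turns $K$ into the unknot.
\item[(ii)] If $n\geq4$, then the commutator subgroup of $\pi(K)$ is not the normal closure of a single element, and $tu(K)>1$.
\end{itemize}
\end{thm}

There is a parallel statement for closed connected oriented $3$--manifolds. A rational homology cobordism from $Y_-$ to $Y$ is \emph{ribbon} if it is built from $Y_-\times[0,1]$ using only $1$-- and $2$--handles~\cite{DLVW}. Gordon and Luecke~\cite{GL} proved that a nonintegral surgery on a knot in $S^3$ is irreducible. Howie~\cite{How} proved that no surgery on a knot in $S^3$ has three connected summands with nonzero first homology. For summands with nonzero first homology, both restrictions persist under ribbon cobordism.

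\begin{thm}\label{thm:surgery}
Suppose that there is a ribbon rational homology cobordism from $Y_1\cs\cdots\cs Y_n$ to $Y$, where $H_1(Y_j;\Z)\neq0$ for every $j$. If $n\geq2$, then $Y$ is not a nonintegral surgery on a knot in $S^3$. If $n\geq3$, then $Y$ is not a surgery on a knot in $S^3$.
\end{thm}

This complements \cite[Theorem~1.5]{IPT}, which concerns integral homology spheres.

Theorems~\ref{thm:main}, \ref{thm:more}(i), and~\ref{thm:surgery} come from one statement in group theory. The \emph{weight} of a group is the least number of elements that normally generate it. Let $F_k$ be the free group on $t_1,\dots,t_k$.

\begin{thm}\label{thm:weight}
For all integers $p_1,p_2,p_3\geq2$ and $k\geq0$, the group $\Z/p_1*\Z/p_2*\Z/p_3*F_k$ has weight at least $k+2$.
\end{thm}

Equality holds if the $p_j$ are pairwise coprime, since then $x_1x_2,\,x_3,\,t_1,\dots,t_k$ normally generate, where $x_j$ generates $\Z/p_j$. Theorem~\ref{thm:more}(ii) comes from a dihedral counterpart, Theorem~\ref{thm:dihedral}.

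We close the introduction with the sources of our argument. The case $k=0$ of Theorem~\ref{thm:weight} is the Scott--Wiegold conjecture, proved by Howie~\cite{How}. The idea of using circle-equivariant maps to $SU(2)$ is his. Solving for additional generators in a compact Lie group is the method of Gerstenhaber and Rothaus~\cite{GR}, which Gordon~\cite{Gor} applied to ribbon concordance. Our systems have more equations than additional generators, so their theorem does not apply, and we carry out a single count that combines the two arguments.

For connected sums themselves, Zhang~\cite{Zha} deduced Scharlemann's theorem from \cite{GL} by passing to double branched covers. Joseph, Klug, Ruppik, and Schwartz~\cite{JKRS} gave a group-theoretic proof for summands with nontrivial determinants, using the Freiheitssatz of \cite{FHR} for a relator that is a square. Jab{\l}onowski~\cite{Jab} applied Howie's theorem to connected sums of three $2$--knots with nontrivial determinants. These results correspond to $k=0$. The new point here is to allow the generators and relations introduced by an arbitrary ribbon concordance.

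\section{Ribbon cobordisms and normal generation}

This section translates the topological problems into group theory. The \emph{distance} of a Dehn surgery is the geometric intersection number of the surgery slope with the meridian.

\begin{lem}\label{lem:surgery}
Let $M'$ be obtained from a compact connected oriented $3$--manifold $M$ by a surgery of distance $s$ on a knot $\ell$. Then $\pi_1(M')$ surjects onto $\pi_1(M)/\nc{\ell^s}$.
\end{lem}

\begin{proof}
Write the slope as $\mu^a\lambda^s$, where $\mu$ and $\lambda$ are a meridian and a longitude of $\ell$. The group $\pi_1(M\smallsetminus\ell)/\nc{\mu,\ \mu^a\lambda^s}$ is a quotient of $\pi_1(M')$, and it is isomorphic to $\pi_1(M)/\nc{\ell^s}$.
\end{proof}

\begin{prp}\label{prp:weight}
Let $Y$ be obtained from $Y_-\cs k(S^1\times S^2)$ by $k$ successive Dehn surgeries on knots. Suppose that a surgery of distance $s$ on a knot in $Y$ yields $S^3$. Then
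\[
\pi_1(Y_-)*\Z/s*F_k
\]
has weight at most $k+1$.
\end{prp}

\begin{proof}
Put $G=\pi_1(Y_-)*F_k$. Applying Lemma~\ref{lem:surgery} to each of the $k$ surgeries in turn, and adding one relator each time, we obtain $r_1,\dots,r_k\in G$ and a surjection
\[
\phi\colon\pi_1(Y)\longrightarrow G/\nc{r_1,\dots,r_k}.
\]
By the same lemma, $\pi_1(Y)$ is normally generated by $\ell^s$, where $\ell$ is the knot that yields $S^3$. Choose $c\in G$ representing $\phi(\ell)$, and let $z$ generate $\Z/s$. Then
\[
(G*\Z/s)/\nc{r_1,\dots,r_k,\ z^{-1}c}\;\cong\;G/\nc{r_1,\dots,r_k,\ c^s}\;=\;1.\qedhere
\]
\end{proof}

We next treat null-homologous twists. Given odd primes $p_1,\dots,p_n$, set
\[
D(p_1,\dots,p_n)=\bigl\langle\, m,x_1,\dots,x_n \bigm| m^2=1,\ x_j^{p_j}=1,\ mx_jm^{-1}=x_j^{-1}\,\bigr\rangle .
\]
This is the amalgamated product of $n$ dihedral groups along a reflection $m$. Let $N_k$ be the kernel of the map $D(p_1,\dots,p_n)*F_k\to\Z/2$ which sends $m$ to the generator and every $x_j$ and $t_i$ to zero. The subgroup $N_k$ is generated by the elements $x_j$, $t_i$, and $t_i':=mt_im^{-1}$.

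\begin{prp}\label{prp:twist}
Suppose that $K_1\cs\cdots\cs K_n\leq K$, and let $p_j$ be a prime dividing $\det K_j$. If the commutator subgroup of $\pi(K)$ is the normal closure of one element, then, for some $k$, the subgroup $N_k$ is the normal closure of $k+1$ elements in $D(p_1,\dots,p_n)*F_k$.
\end{prp}

\begin{proof}
Put $J=K_1\cs\cdots\cs K_n$, and let $E$ be the exterior of a ribbon concordance from $J$ to $K$. Let $k$ be the number of local minima, which is also the number of saddles. As in \cite[Lemma~3.1]{Gor}, $E$ is built from the exterior of $J$ with $k$ one-handles and $k$ two-handles, and dually from the exterior of $K$ with two-handles and three-handles. Hence
\[
\pi_1(E)=(\pi(J)*F_k)/\nc{r_1,\dots,r_k},
\]
and $\pi(K)\to\pi_1(E)$ is surjective. Let $\varphi\colon\pi(J)*F_k\to H_1(E)\cong\Z$ be the natural map, and let $\mu\in\pi(J)$ be a meridian with $\varphi(\mu)=1$. Replacing $t_i$ by $t_i\mu^{-\varphi(t_i)}$, we may assume that $\varphi(t_i)=0$. Being a quotient of $\pi(K)$, the group $\pi_1(E)$ has commutator subgroup normally generated by one element. If $r_0$ is a lift of this element, then $\nc{r_0,\dots,r_k}=\ker\varphi$.

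Since $p_j$ divides $\det K_j$, a nontrivial Fox $p_j$--coloring maps $\pi(K_j)$ onto the dihedral group $\langle m,x_j\rangle$, and we may assume that a chosen meridian maps to $m$. The group $\pi(J)$ is the amalgamated product of the $\pi(K_j)$ along $\mu$. We therefore obtain a surjection
\[
\psi\colon\pi(J)*F_k\longrightarrow D(p_1,\dots,p_n)*F_k
\]
with $\psi(\mu)=m$ and $\psi(t_i)=t_i$. Its composition with the map to $\Z/2$ is $\varphi$ modulo $2$. As $\psi(\mu^2)=1$, it follows that $\psi(\ker\varphi)=N_k$. Thus $N_k$ is the normal closure of $\psi(r_0),\dots,\psi(r_k)$.
\end{proof}

\section{Constraint from $SU(2)$ representations}

Write quaternions as $a+b\qj$ with $a,b\in\C=\R+\R\qi$. Identify $SU(2)$ with the unit quaternions and $SO(3)$ with $SU(2)/\{\pm1\}$. Let $S^2$ be the sphere of imaginary unit quaternions, and let $S^1\subset S^2$ be the great circle orthogonal to $\qj$. For $u\in S^2$ we have $e^{\theta u}=\cos\theta+u\sin\theta$.

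The group $U(1)$ acts on the quaternions by
\[
\lambda\cdot(a+b\qj)=a+\lambda b\qj .
\]
This is conjugation by a square root of $\lambda$, so the action is by algebra automorphisms. It rotates $S^2$ about the poles $\pm\qi$, and $\lambda=-1$ acts on $S^1$ as a reflection fixing $\pm\qi$. We treat two cases together:
\begin{itemize}
\item[(C)] $n=3$, \ $\T=U(1)$, \ and $X=S^2\times S^2\times SU(2)^k$;
\item[(R)] $n=4$, \ $\T=\{\pm1\}$, \ and $X=S^1\times S^1\times S^1\times SU(2)^k$.
\end{itemize}
We write points of $X$ as $(u_2,\dots,u_n;g_1,\dots,g_k)$. The diagonal action of $\T$ on $X$ is free away from its fixed points, which are
\[
z(\epsilon,\tau)=(\epsilon_2\qi,\dots,\epsilon_n\qi;\ e^{\tau_1\qi},\dots,e^{\tau_k\qi}),
\qquad \epsilon_j\in\{\pm1\},\quad\tau_i\in\R/2\pi\Z .
\]
Given real numbers $\theta_1,\dots,\theta_n$, put
\[
\theta(\epsilon)=\theta_1+\epsilon_2\theta_2+\cdots+\epsilon_n\theta_n,
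\qquad
\mathcal E=\{\epsilon\mid\sin\theta(\epsilon)>0\}.
\]

The following proposition is the source of all our obstructions.

\begin{prp}\label{prp:count}
Let $W_0,\dots,W_k\colon X\to SU(2)$ be smooth $\T$--equivariant maps such that
\begin{equation}\label{eq:fixed}
W_0\bigl(z(\epsilon,\tau)\bigr)=e^{\theta(\epsilon)\qi},
\qquad
W_i\bigl(z(\epsilon,\tau)\bigr)=e^{\tau_i\qi}\quad(1\leq i\leq k).
\end{equation}
Suppose that $(W_0,\dots,W_k)$ takes neither of the values $(\pm1,1,\dots,1)$. Then
\[
\sum_{\epsilon\in\mathcal E}\epsilon_2\epsilon_3=0\quad\text{in case \textup{(C)}},
\qquad\qquad
|\mathcal E|\text{ is even}\quad\text{in case \textup{(R)}}.
\]
\end{prp}

\begin{proof}
Write $W_i=a_i+b_i\qj$. On the invariant open set
\[
\mathcal U=\{\Im a_0>0,\ \Re a_1>0,\ \dots,\ \Re a_k>0\}\subset X,
\]
define
\[
f=(\Im a_1,\dots,\Im a_k;\ b_0,\dots,b_k)\colon\mathcal U\longrightarrow V=\R^k\oplus\C^{k+1}.
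\]
This map is equivariant, where $\T$ acts trivially on $\R^k$ and by scalar multiplication on $\C^{k+1}$. Its zeros are the points at which $W_1=\cdots=W_k=1$ and $W_0=e^{\phi\qi}$ with $0<\phi<\pi$. By hypothesis, allowing $\phi=0$ and $\phi=\pi$ adds no points. Hence $f^{-1}(0)$ is closed in $X$, and so is compact. By \eqref{eq:fixed}, the zeros fixed by $\T$ are exactly the points $z_\epsilon:=z(\epsilon,0)$ with $\epsilon\in\mathcal E$.

We now make $f$ transverse to $0$ by two equivariant perturbations. Both have compact support in $\mathcal U$, so the zero set stays compact. Neither changes $f$ on the fixed set.

For $\epsilon\in\mathcal E$, split $T_{z_\epsilon}X=\R^k\oplus\nu$, where $\R^k$ is tangent to the fixed set, with coordinates $\tau_i$, and $\T$ acts on $\nu$ by scalar multiplication. Here $\nu\cong\C^{k+2}$ in case (C), and $\nu\cong\R^{2k+3}$ in case (R). Equivariance and \eqref{eq:fixed} give
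\[
df_{z_\epsilon}=\mathrm{id}_{\R^k}\oplus\Lambda,\qquad\Lambda\colon\nu\longrightarrow\C^{k+1},
\]
where $\Lambda$ is complex linear in case (C) and real linear in case (R). Choose a linear map $L$ of the same kind such that $\Lambda+L$ is surjective. In an equivariant chart $(\tau,v)\in\R^k\oplus\nu$ centered at $z_\epsilon$, add $\beta(\tau,v)\,(0,Lv)$ to $f$, where $\beta$ is an invariant bump function with small support which equals $1$ near the origin. After doing this for every $\epsilon\in\mathcal E$, the map $f$ is a submersion at each fixed zero.

The zeros at which $f$ is not a submersion now form a compact subset of the free part $\mathcal U^*$ of $\mathcal U$. Equivariant maps $\mathcal U^*\to V$ are the sections of the vector bundle $(\mathcal U^*\times V)/\T$ over the manifold $\mathcal U^*/\T$. The usual transversality theorem for sections therefore gives a second perturbation, with compact support in $\mathcal U^*$, after which $0$ is a regular value of $f$.

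The zero set $Z$ is now a closed invariant submanifold. Its dimension is $\dim X-(3k+2)$, which is $2$ in case (C) and $1$ in case (R). Its fixed points are the $z_\epsilon$ with $\epsilon\in\mathcal E$, and $\T$ acts by scalar multiplication on $T_{z_\epsilon}Z=\ker(\Lambda+L)$.

In case (R), $Z$ is a union of circles with an involution whose fixed points are isolated. Each circle contains either no fixed points or two, so $|\mathcal E|$ is even.

In case (C), orient $X$ and $V$, and give $Z$ the preimage orientation. The tangent planes of $S^2$ at $\qi$ and $-\qi$ both equal $\C\qj$. Their complex orientation agrees with the orientation of $S^2$ at one pole and disagrees at the other. Hence the standard orientation of $\R^k$ and the complex orientation of $\nu$ together give $\eta\epsilon_2\epsilon_3$ times the orientation of $T_{z_\epsilon}X$, for a sign $\eta$ independent of $\epsilon$. The differential $df_{z_\epsilon}$ is the sum of the identity and a complex linear surjection. So, for the standard orientation of $V$, the circle rotates $T_{z_\epsilon}Z$ in the sense $\eta\epsilon_2\epsilon_3$. A closed connected oriented surface with a circle action having an isolated fixed point is a sphere rotated about two poles, and the senses of rotation at the two poles are opposite. Summing over the components of $Z$ gives $\sum_{\epsilon\in\mathcal E}\epsilon_2\epsilon_3=0$.
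\end{proof}

To arrange \eqref{eq:fixed} for maps defined by words, we normalize their exponent sums.

\begin{lem}\label{lem:normalize}
Let $p_1,\dots,p_n$ be primes, let $A_0=\Z/p_1\oplus\cdots\oplus\Z/p_n$, and let $\alpha\colon G\to A_0\oplus\Z^k$ be a homomorphism. Suppose that the images of $w_0,\dots,w_k\in G$ generate $A_0\oplus\Z^k$. Then the $p_j$ are distinct. Moreover, without changing the subgroup generated by the $w_i$, we may arrange that $\alpha(w_0)$ generates $A_0$ and that $\alpha(w_i)$ is the $i$th basis vector $\mathbf e_i$ of $\Z^k$ for $1\leq i\leq k$.
\end{lem}

\begin{proof}
Permuting the $w_i$, inverting one of them, and multiplying one by a power of another do not change the subgroup they generate. These moves perform all integer row operations on the $(k+1)\times k$ matrix formed by the $\Z^k$--components of the $\alpha(w_i)$. Its rows generate $\Z^k$, so we may arrange that $\alpha(w_0)\in A_0$ and $\alpha(w_i)\in\mathbf e_i+A_0$ for $i\geq1$. A linear combination of the $\alpha(w_i)$ then lies in $A_0$ only if it is a multiple of $\alpha(w_0)$. Thus $\alpha(w_0)$ generates $A_0$, which forces the $p_j$ to be distinct. Finally, multiply each $w_i$ with $i\geq1$ by a power of $w_0$ to remove its $A_0$--component.
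\end{proof}

We can now prove the group-theoretic theorem from the introduction.

\begin{restated}{Theorem}{thm:weight}
For all integers $p_1,p_2,p_3\geq2$ and $k\geq0$, the group $\Z/p_1*\Z/p_2*\Z/p_3*F_k$ has weight at least $k+2$.
\end{restated}

\begin{proof}
Weight does not increase under quotients, so we may assume that the $p_j$ are prime. Call the group $\Gamma$, let $x_j$ generate $\Z/p_j$, and suppose that $w_0,\dots,w_k$ normally generate $\Gamma$. Apply Lemma~\ref{lem:normalize} to the abelianization of $\Gamma$. The $p_j$ are distinct, and after replacing each $x_j$ by a suitable power, we may assume that $w_0$ is homologous to $x_1x_2x_3$ and that $w_i$ is homologous to $t_i$ for $i\geq1$.

Represent each $w_i$ by a word in the letters $x_j$ and $t_1,\dots,t_k$. After multiplying these words by powers of the $x_j^{p_j}$, the exponent sum of each $x_j$ is exactly $1$ in the word for $w_0$ and exactly $0$ in the other words. Set
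\[
\theta_j=\frac{\lfloor p_j/2\rfloor}{p_j}\,\pi\in\Bigl[\frac\pi3,\frac\pi2\Bigr].
\]
Working in case (C), define $W_i\colon X\to SU(2)$ by substituting
\begin{equation}\label{eq:substitute}
x_1\mapsto e^{\theta_1\qi},\qquad x_j\mapsto e^{\theta_ju_j}\quad(2\leq j\leq n),\qquad t_l\mapsto g_l\quad(1\leq l\leq k)
\end{equation}
into the word for $w_i$. These maps are equivariant, because $\T$ acts by algebra automorphisms fixing $\qi$. At a fixed point all the substituted elements commute, so the exponent sums give \eqref{eq:fixed}.

Since $p_j\theta_j\in\pi\Z$, the substitution \eqref{eq:substitute} defines a homomorphism $\Gamma\to SO(3)$ at every point of $X$. It is nontrivial, as $e^{\theta_1\qi}\neq\pm1$, and therefore it cannot kill all of $w_0,\dots,w_k$. Hence $(W_0,\dots,W_k)$ omits the values $(\pm1,1,\dots,1)$, and Proposition~\ref{prp:count} applies.

The primes are distinct, so the $\theta_j$ are not all equal to $\pi/3$. Thus
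\[
\theta(+,+)\in\Bigl(\pi,\frac{3\pi}2\Bigr],\qquad
\theta(+,-),\ \theta(-,+)\in\Bigl[\frac\pi6,\frac{2\pi}3\Bigr],\qquad
\theta(-,-)\in\Bigl[-\frac{2\pi}3,-\frac\pi6\Bigr].
\]
It follows that $\mathcal E=\{(+,-),(-,+)\}$ and $\sum_{\epsilon\in\mathcal E}\epsilon_2\epsilon_3=-2$. This contradicts Proposition~\ref{prp:count}.
\end{proof}

Case (R) gives the dihedral counterpart.

\begin{thm}\label{thm:dihedral}
For all odd primes $p_1,\dots,p_4$ and all $k\geq0$, the subgroup $N_k$ is not the normal closure of $k+1$ elements in $\Gamma=D(p_1,\dots,p_4)*F_k$.
\end{thm}

\begin{proof}
Suppose that $N_k=\nc{w_0,\dots,w_k}$, and let $A_0=\Z/p_1\oplus\cdots\oplus\Z/p_4$. There is a surjection
\[
\Gamma\longrightarrow(A_0\oplus\Z^k)\rtimes\Z/2,
\]
where $\Z/2$ acts by negation, which sends $m$ to the generator of $\Z/2$ and sends the $x_j$ and $t_i$ to the standard generators. It restricts to a surjection $\alpha\colon N_k\to A_0\oplus\Z^k$ with $\alpha(t_i')=-\mathbf e_i$. Conjugation in $\Gamma$ changes $\alpha$ only by a sign, so the $\alpha(w_i)$ generate $A_0\oplus\Z^k$. By Lemma~\ref{lem:normalize}, we may assume that $p_1>p_2>p_3>p_4\geq3$ and that $\alpha(w_i)=\mathbf e_i$ for $i\geq1$. After replacing each $x_j$ by a suitable power, we may also assume that $\alpha(w_0)=\alpha(x_1x_2x_3x_4)$.

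Represent each $w_i$ by a word in the letters $x_j$, $t_l$, and $t_l'$. As in the previous proof, arrange that the exponent sum of each $x_j$ is exactly $1$ in the word for $w_0$ and exactly $0$ in the other words.

We next choose the angles. Put $\delta_j=\pi/(2p_j)$ for $j=2,3,4$, so that $\delta_2<\delta_3<\delta_4$. The open interval
\[
(\delta_3+\delta_4-\delta_2,\ \delta_3+\delta_4+\delta_2)
\]
has length $\pi/p_2>\pi/p_1$, so it contains an odd multiple $\delta_1$ of $\pi/(2p_1)$. Note that
\begin{equation}\label{eq:small}
0<\delta_1<\delta_2+\delta_3+\delta_4\leq\frac\pi2\Bigl(\frac17+\frac15+\frac13\Bigr)<\frac\pi2 .
\end{equation}
Set $\theta_j=\pi/2+\delta_j$ for $1\leq j\leq4$. Since $p_j$ is odd, $p_j\theta_j\in\pi\Z$. By \eqref{eq:small}, $e^{\theta_1\qi}\neq\pm1$.

Working in case (R), define $W_i\colon X\to SU(2)$ by the substitution \eqref{eq:substitute}, together with $t_l'\mapsto\qj g_l\qj^{-1}$. The nontrivial element of $\T$ sends $\qj$ to $-\qj$, so it commutes with conjugation by $\qj$. Hence the $W_i$ are equivariant. Since $\qj e^{\tau\qi}\qj^{-1}=e^{-\tau\qi}$, our normalization gives \eqref{eq:fixed}.

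For $u\in S^1$ we have $\qj e^{\theta u}\qj^{-1}=e^{-\theta u}$. Thus, at every point of $X$, the substitution extends by $m\mapsto\qj$ to a homomorphism $\Gamma\to SO(3)$. This homomorphism does not kill $x_1\in N_k$, so it cannot kill all of $w_0,\dots,w_k$. Proposition~\ref{prp:count} now shows that $|\mathcal E|$ is even.

On the other hand, put $\delta(\epsilon)=\delta_1+\epsilon_2\delta_2+\epsilon_3\delta_3+\epsilon_4\delta_4$. By \eqref{eq:small}, $|\delta(\epsilon)|<\pi$. By the choice of $\delta_1$, we have $\delta(-,-,-)<0$, while for every other $\epsilon$,
\[
\delta(\epsilon)\geq\delta_1+\delta_2-\delta_3-\delta_4>0 .
\]
Moreover, $\theta(\epsilon)=\delta(\epsilon)+\frac\pi2(1+\epsilon_2+\epsilon_3+\epsilon_4)$, and therefore
\[
\sin\theta(\epsilon)=\epsilon_2\epsilon_3\epsilon_4\,\sin\delta(\epsilon).
\]
So $\mathcal E$ consists of $(-,-,-)$ and the four triples with $\epsilon_2\epsilon_3\epsilon_4=1$. Hence $|\mathcal E|=5$, a contradiction.
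\end{proof}

\begin{rmk}
Theorem~\ref{thm:dihedral} fails for three primes. By \cite[Theorem~E]{Jab}, the commutator subgroup of $(\Z/3*\Z/5*\Z/7)\rtimes\Z$, with $\Z$ acting by inversion on each factor, is the normal closure of one element. The same then holds for $N_0\subset D(3,5,7)$.
\end{rmk}

\section{Applications to unknotting and Dehn surgery}

\subsection{Obstructions to a single unknotting move}

Let $\Sigma(L)$ denote the double cover of $S^3$ branched over a link $L$. The preimage of a ball meeting $L$ in a trivial two-string tangle is a solid torus. Consequently, a rational tangle replacement of distance $s$ changes $\Sigma(L)$ by a Dehn surgery of distance $s$; this is the Montesinos trick~\cite{Mon}.

\begin{prp}\label{prp:knots}
Suppose that $K_1\cs\cdots\cs K_n\leq K$, and let $p_j$ be a prime dividing $\det K_j$. If a rational tangle replacement of distance $s$ turns $K$ into the unknot, then, for some $k$, the group
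\[
\Z/p_1*\cdots*\Z/p_n*\Z/s*F_k
\]
has weight at most $k+1$.
\end{prp}

\begin{proof}
Put $J=K_1\cs\cdots\cs K_n$. A ribbon concordance from $J$ to $K$ may be arranged to consist of $k$ births followed by $k$ saddles. Thus $K$ is obtained by $k$ band moves from the split union of $J$ with a $k$--component unlink. The double branched cover of this split union is $\Sigma(J)\cs k(S^1\times S^2)$, and $\Sigma(K)$ is obtained from it by $k$ Dehn surgeries. By assumption, a further surgery of distance $s$ yields $S^3$. Proposition~\ref{prp:weight} shows that $\pi_1(\Sigma(J))*\Z/s*F_k$ has weight at most $k+1$.

Finally, $\pi_1(\Sigma(J))$ is the free product of the groups $\pi_1(\Sigma(K_j))$. The $j$th factor surjects onto $\Z/p_j$, since $H_1(\Sigma(K_j))$ has order $\det K_j$.
\end{proof}

Our main theorem follows at once.

\begin{restated}{Theorem}{thm:main}
Suppose that $K_1\cs K_2\leq K$, where $\det K_1>1$ and $\det K_2>1$. Then no rational tangle replacement of distance at least two turns $K$ into the unknot. In particular, $u(K)>1$, and Conjecture~\ref{conj:band} holds for every band sum of $K_1$ and $K_2$.
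\end{restated}

\begin{proof}
Suppose that there is such a replacement, of distance $s\geq2$. By Proposition~\ref{prp:knots}, some group $\Z/p_1*\Z/p_2*\Z/s*F_k$ has weight at most $k+1$. This contradicts Theorem~\ref{thm:weight}.

A knot with $u(K)\leq1$ is turned into the unknot by one crossing change, which we take to be nugatory if $u(K)=0$. Hence $u(K)>1$. The statement about band sums follows from Miyazaki's theorem~\cite{Miy}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:classes}]
We check that each property excludes determinant one. The determinant of an alternating knot is at least its crossing number~\cite{Cro}. The knot tables~\cite{Rol} show that no prime knot with at most nine crossings has determinant one. The Arf invariant vanishes exactly when the determinant is $\pm1$ modulo $8$. Finally, if the determinant is one, then the symmetrized Seifert form is even and unimodular, so its signature is divisible by $8$.
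\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:more}]
The determinant is multiplicative under connected sum, so by grouping summands we may take $n=3$ in (i) and $n=4$ in (ii).

For (i), suppose that some rational tangle replacement turns $K$ into the unknot. Apply Proposition~\ref{prp:knots} and kill the factor $\Z/s$. Then some group $\Z/p_1*\Z/p_2*\Z/p_3*F_k$ has weight at most $k+1$, contradicting Theorem~\ref{thm:weight}.

For (ii), the first assertion follows from Proposition~\ref{prp:twist} and Theorem~\ref{thm:dihedral}. Suppose that $tu(K)\leq1$. Then surgery of distance one on some null-homologous curve $\ell$ in the exterior of $K$ yields a solid torus. By Lemma~\ref{lem:surgery}, $\pi(K)/\nc{\ell}$ is cyclic. Since $\ell$ is null-homologous, $\nc{\ell}$ is the commutator subgroup of $\pi(K)$. This contradicts the first assertion.
\end{proof}

\begin{rmk}\label{rmk:examples}
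Consider the sum of the rational tangles of slopes $a/b$ and $c/d$. Its denominator closure is a connected sum of two-bridge links with determinants $|b|$ and $|d|$. Its numerator closure is a two-bridge link with determinant $|ad+bc|$. The two closures differ by one band move.

The slopes $1/3$ and $-2/5$ show that one band move turns the connected sum of a trefoil and the figure-eight knot into the unknot. So Theorem~\ref{thm:main} fails for distance one, and Theorem~\ref{thm:more}(i) fails for $n=2$.

The slopes $1/5$ and $-1/3$ show that $J=T_{2,5}\cs-T_{2,3}$ is obtained from a Hopf link by one band move. The Hopf link bounds two disks in $B^4$ meeting transversely in one point, whose complement has fundamental group $\Z^2$. Attaching the band gives an immersed disk bounded by $J$, with one double point, and adds a relation identifying the two meridians. The complement of this disk therefore has fundamental group $\Z$. This is why our argument has to keep track of the numbers of handles in the concordance, and not only of the fundamental group of the resulting disk complement.
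\end{rmk}

\subsection{Obstructions to surgery on a knot}

It remains to prove the statement for $3$--manifolds.

\begin{restated}{Theorem}{thm:surgery}
Suppose that there is a ribbon rational homology cobordism from $Y_1\cs\cdots\cs Y_n$ to $Y$, where $H_1(Y_j;\Z)\neq0$ for every $j$. If $n\geq2$, then $Y$ is not a nonintegral surgery on a knot in $S^3$. If $n\geq3$, then $Y$ is not a surgery on a knot in $S^3$.
\end{restated}

\begin{proof}
Put $Y_-=Y_1\cs\cdots\cs Y_n$. The cobordism has Euler characteristic zero, so it has the same number $k$ of $1$--handles and $2$--handles. Thus $Y$ is obtained from $Y_-\cs k(S^1\times S^2)$ by $k$ Dehn surgeries.

Suppose that $Y$ is the result of $r/s$--surgery on a knot in $S^3$, where $r$ and $s\geq0$ are coprime. A surgery of distance $s$ on the dual knot recovers $S^3$. Each $\pi_1(Y_j)$ surjects onto $\Z/p_j$ for some prime $p_j$, so Proposition~\ref{prp:weight} shows that
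\[
\Z/p_1*\cdots*\Z/p_n*\Z/s*F_k
\]
has weight at most $k+1$. If $n\geq3$, or if $n\geq2$ and $s\neq1$, this group surjects onto a free product of three nontrivial finite cyclic groups and $F_k$. This contradicts Theorem~\ref{thm:weight}.
\end{proof}

Both thresholds in Theorem~\ref{thm:surgery} are sharp. Nonintegral surgeries on the unknot give lens spaces, and $pq$--surgery on $T_{p,q}$ is a connected sum of two lens spaces~\cite{Mos}.

\begin{rmk}
If $\det K_j=1$, then $\pi_1(\Sigma(K_j))$ is perfect and has no nontrivial cyclic quotient. By Proposition~\ref{prp:weight}, the remaining cases of Conjecture~\ref{conj:band} would follow from a version of Theorem~\ref{thm:weight} in which one or two of the cyclic factors are replaced by these perfect groups. We do not know whether such a version holds. For three arbitrary nontrivial factors, even the case $k=0$ is a conjecture of Gordon; see the introduction of \cite{CL}.
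\end{rmk}

\end{document}
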